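\documentclass[a4paper]{amsart}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{remarks}{Remarks}
\newtheorem*{proofofkernel}{Proof of $\eqref{eq:kernel}$}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\wt}{\widetilde}
\newcommand{\x}{{\bf x}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\lcm}{lcm}

\title[Suslin's conjecture over global fields]{Twisted Laurent series rings and\\ Suslin's conjecture over global fields}
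\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suslin conjectured that a central simple algebra whose index is not squarefree
has a non-trivial reduced Whitehead group over some extension of its centre.
Merkurjev proved this when the index is divisible by $4$.
This paper proves the conjecture for all algebras over global and local fields,
odd index included.
More precisely, if $m^2$ divides the index
then the generic element of $\SK_1$ has order divisible by $m$.
For $m>1$ it follows that the group $\SL_1(A)$ is not retract rational.
The proof applies over any field to algebras that are suitably ramified
at one discrete valuation.
The conjecture in full generality is not settled here.
\end{abstract}

\maketitle

Let $A$ be a central simple algebra over an infinite field $F$,
let $G=\SL_1(A)$ be the algebraic group of elements of reduced norm $1$,
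and let $\SK_1(A)=G(F)/[A^\times,A^\times]$ be the reduced Whitehead group.
It is a torsion abelian group that depends only on the Brauer class of $A$.
The generic point of $G$ defines an element of $\SK_1(A_{F(G)})$,
whose order we denote by $\nu(A)$.
If the index of $A$ is squarefree then $\nu(A)=1$ by Wang's theorem \cite{wang}.
Suslin \cite{suslin} conjectured the converse.

We extend scalars until $A$ becomes equivalent to
a twisted Laurent series ring $D((\x,\wt\sigma))$,
or to its analogue in mixed characteristic,
in which $D$ is noncommutative and $\wt\sigma$ moves the centre of $D$.
Hanke \cite{hanke} used a ring of this shape to write down a noncrossed product.
We show that such rings also acquire elements of reduced norm $1$
that are not products of commutators.

\begin{theorem}
Let $F$ carry a discrete valuation,
and let $\Delta$ be the division algebra underlying the completion of $A$.
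Assume that $\Delta$ is split by an unramified extension.
Let $e$ be its ramification index and $f$ the exponent of its residue division algebra.
If $m$ divides $e$ and also divides $\lcm(e/m,f)$, then $m$ divides $\nu(A)$.
In particular, a prime $p$ divides $\nu(A)$ whenever $p\mid e$ and $p^2\mid\ind\Delta$.
\end{theorem}

\begin{corollary}
The integer $m$ divides $\nu(A)$ in each of the following cases.
\begin{enumerate}
\item[(i)] $F$ is a global or local field, and $m^2$ divides the index of $A$.
\item[(ii)] $F=F_0(x_1,\dots,x_n)$ is a rational function field
over an algebraically closed, local or global field $F_0$ of characteristic $0$,
and $m^2$ divides the exponent of $A$.
\end{enumerate}
Thus Suslin's conjecture holds over global fields, over local fields,
and over $F_0(x_1,x_2)$ for $F_0$ algebraically closed of characteristic $0$.
Over these fields $\SL_1(A)$ is not retract rational unless the index of $A$ is squarefree.
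\end{corollary}

We start with a well-known specialization principle:
\begin{equation}
\label{eq:generic}
\text{$\nu(A)$ annihilates $\SK_1(A_K)$ for every field extension $K/F$.}
\end{equation}
To see this, write the $\nu(A)$-th power of the generic point as a product of commutators.
The entries of these commutators are regular and invertible on a dense open set $U\subseteq G$.
So $\nu(A)$ kills the class of every element of $U(K)$.
Since $G$ is unirational and $K$ is infinite,
every element of $G(K)$ is a product of two elements of $U(K)$.
This proves \eqref{eq:generic}.
For the theorem it is therefore enough to find one field $K\supseteq F$
such that $\SK_1(A_K)$ has an element of order $m$.

Let $K$ be a complete discretely valued field with uniformizer $t$ and residue field $k$.
Let $\Delta$ be a central division algebra over $K$ that is split by an unramified extension.
By Witt's theorem its Brauer class can be written uniquely as
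\begin{equation}
\label{eq:witt}
[\Delta]=\beta+(\chi,t),\qquad \beta\in\Br(k),\quad \chi\in H^1(k,\Q/\Z),
\end{equation}
where $\beta$ and $\chi$ are lifted to unramified classes over $K$.
The order of $[\Delta]$ is the least common multiple of the orders of $\beta$ and $\chi$.
Let $L/k$ be the cyclic extension defined by $\chi$,
and let $D$ be the residue division algebra of $\Delta$.
We need the following facts, see Jacob and Wadsworth \cite[\S 5]{jw} and Ershov \cite{ershov}.
The centre of $D$ is $L$ and its class in $\Br(L)$ is $\beta_L$.
The ramification index of $\Delta$ is $e=[L:k]$, and $\ind\Delta=e\cdot\ind D$.
Conjugation by a uniformizer of $\Delta$ induces an automorphism $\wt\sigma$ of $D$
whose restriction $\sigma$ to $L$ generates $\Gal(L/k)$.
The algebra $\Delta$ contains an unramified maximal subfield.
Finally, every unit $x$ of the valuation ring of $\Delta$ satisfies
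\begin{equation}
\label{eq:norm}
\ovl{\Nrd_\Delta(x)}=N_{L/k}\bigl(\Nrd_D(\ovl x)\bigr).
\end{equation}

Every finitely generated separable extension $k'/k$
is the residue field of a complete discretely valued extension $K'/K$
in which $t$ remains a uniformizer.
Over $K'$ the class \eqref{eq:witt} becomes $\beta_{k'}+(\chi_{k'},t)$.
We call this \emph{extending the residue field}.
If $k'/k$ is regular then $\chi$ keeps its order.

The group $\cN:=\Nrd_D(D^\times)\subseteq L^\times$ is stable under $\sigma$,
and it depends only on the class $\beta_L$.
Put
$$
W(\Delta):=\frac{\{w\in\cN \mid N_{L/k}(w)=1\}}{\{\sigma(u)/u \mid u\in\cN\}}.
$$
We claim that $x\mapsto\Nrd_D(\ovl x)$ induces a surjective homomorphism
\begin{equation}
\label{eq:onto}
\SK_1(\Delta)\lra W(\Delta).
\end{equation}
Let $V$ be the unit group of the valuation ring of $\Delta$.
An element of reduced norm $1$ lies in $V$,
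and by \eqref{eq:norm} its image lies in the numerator of $W(\Delta)$.
The homomorphism $V\to\cN/\{\sigma(u)/u\}$ is invariant under conjugation by $\Delta^\times$.
So it kills $[\Delta^\times,V]$,
which equals $[\Delta^\times,\Delta^\times]$ because $\Delta^\times/V$ is cyclic.
For surjectivity, let $y\in D^\times$ satisfy $N_{L/k}(\Nrd_D(y))=1$, and lift $y$ to $x\in V$.
By \eqref{eq:norm}, $\Nrd_\Delta(x)$ is a principal unit of $K$.
It is therefore the norm of a principal unit $x_1$ of an unramified maximal subfield.
Then $xx_1^{-1}$ has reduced norm $1$ and residue $y$, which proves the claim.

If $\Delta$ is unramified then $\Delta^\times=K^\times V$,
and the same argument shows that reduction maps $\SK_1(\Delta)$ onto $\SK_1(D)$.
Extending the residue field to $k(\SL_1(D))$ and using \eqref{eq:generic}, we get
\begin{equation}
\label{eq:inertial}
\text{$\nu(D)$ divides $\nu(\Delta)$ if $\Delta$ is unramified and $k$ is infinite.}
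\end{equation}

Elements of $W(\Delta)$ will be detected in the group
$H^3(k):=H^3(k,\Q/\Z(2))$,
defined in every characteristic as in \cite[Part~II, App.~A]{gms}.
There is a bilinear cup product $k^\times\times\Br(k)\to H^3(k)$,
written $(c)\cup\gamma$, with three standard properties.
\begin{itemize}
\item[(a)] $\cor_{L/k}((z)\cup\gamma_L)=(N_{L/k}z)\cup\gamma$
for $L/k$ finite separable and $z\in L^\times$.
\item[(b)] $(u)\cup[B]=0$ if $u$ is a non-zero reduced norm from the algebra $B$.
\item[(c)] Over a complete discretely valued field with uniformizer $\pi$,
the product of $(\pi)$ with an unramified Brauer class
has the same order as that class has over the residue field.
\end{itemize}
For the part of (c) concerning the residue characteristic see Kato \cite{kato}.
We also use a consequence of Rost's theory of invariants of degree $3$:
\begin{equation}
\label{eq:kernel}
\text{\begin{minipage}{10cm}
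Let $L/k$ be a finite separable extension, $B$ a central simple $L$-algebra
and $w\in L^\times$.
Let $E$ be the Weil restriction to $k$ of the $L$-variety $\Nrd_B(y)=w$.
Then every element of the kernel of $H^3(k)\to H^3(k(E))$
is a multiple of $\cor_{L/k}((w)\cup[B])$.
\end{minipage}}
\end{equation}
Its derivation from the published results is given at the end of the paper.

Suppose that $\gamma\in\Br(k)$ is a multiple of $\beta$ and is killed by $[L:k]$.
By Hilbert's Theorem~90, an element $w\in\cN$ of norm $1$ has the form $\sigma(z)/z$,
with $z\in L^\times$ unique up to a factor in $k^\times$.
Define
\begin{equation}
\label{eq:inv}
r_\gamma(w):=(N_{L/k}z)\cup\gamma\in H^3(k).
\end{equation}
Multiplying $z$ by $c\in k^\times$ adds $(c)\cup[L:k]\gamma=0$.
So $r_\gamma$ is well defined, and it is a homomorphism.
If $z\in\cN$ then $r_\gamma(w)=\cor_{L/k}((z)\cup\gamma_L)=0$ by (a) and (b),
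since $\gamma_L$ is a multiple of $[D]$.
Hence $r_\gamma$ is a homomorphism $W(\Delta)\to H^3(k)$.

We now prove the theorem, assuming as we may that $m>1$.
Replace $F$ by its completion $K$ and write the class of $A$ as in \eqref{eq:witt}.
We enlarge $K$ three times.
After the first two enlargements we keep the letters $K,k,t,\beta,\chi,L,D,\Delta$
for the new objects.

The first enlargement moves part of the ramification into the residue algebra.
Put $d=e/m$.
Adjoin to $K$ an indeterminate $a$, with the Gauss valuation,
then an element $s$ with $s^d=t/a$, and complete.
The new field has residue field $k(a)$ and uniformizer $s$.
Since $t=as^d$, the class of $A$ becomes
$$
\bigl(\beta+(\chi,a)\bigr)+(d\chi,s).
$$
The character $d\chi$ has order $m$.
Let $L_0\subseteq L$ be the extension of $k$ that it defines.
The character $\chi_{L_0}$ has order $d$,
and the order of $\beta_{L_0}$ is a multiple of the order $f$ of $\beta_L$.
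Thus the order of $\beta+(\chi,a)$ over $L_0((a))$ is a multiple of $\lcm(d,f)$,
and the same then holds over $L_0(a)$.
By the hypothesis on $m$, we may assume from now on that
$$
[L:k]=m \qquad\text{and}\qquad m \text{ divides the order of } \beta_L .
$$

The second enlargement makes the invariant \eqref{eq:inv} available.
Choose a multiple $\gamma$ of $\beta$ such that $\gamma_L$ has order exactly $m$.
The class $m\gamma$ is split by $L$.
Extend the residue field to the function field $k_1$
of the Severi--Brauer variety of an algebra in the class $m\gamma$.
The extension $k_1/k$ is regular and splits $m\gamma$.
The compositum $Lk_1$ is purely transcendental over $L$,
so $\gamma$ still has order $m$ over it.
We may therefore assume in addition that
$$
m\gamma=0 \qquad\text{and}\qquad \gamma_L \text{ has order } m .
$$

The third enlargement produces the element.
Let $\omega_1,\dots,\omega_m$ be a basis of $L/k$ and let $z_1,\dots,z_m$ be indeterminates.
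Put
$$
k_2=k(z_1,\dots,z_m),\qquad L_2=Lk_2,\qquad
z=\sum_{i=1}^m z_i\omega_i,\qquad w=\frac{\sigma(z)}{z}.
$$
The polynomial $N_{L_2/k_2}(z)$ is a product of $m$ distinct linear forms over $L$,
which are permuted transitively by $\Gal(L/k)$.
So it is irreducible over $k$.
The residue field of the corresponding valuation of $k_2$
is the function field of the hyperplane $z=0$ over $L$.
This field is purely transcendental over $L$, and $\gamma$ has order $m$ over it.
By (c), and because $m\gamma=0$,
\begin{equation}
\label{eq:order}
(N_{L_2/k_2}z)\cup\gamma \quad\text{has order $m$ in } H^3(k_2).
\end{equation}

Let $E$ be the Weil restriction from $L_2$ to $k_2$ of the variety
$$
\Nrd(y)=w,\qquad y\in D\otimes_L L_2 ,
$$
and put $k'=k_2(E)$ and $L'=Lk'$.
As $E$ is geometrically integral, $k'/k$ is regular.
The class of $D\otimes_LL_2$ is the restriction of $\beta$, and $w$ has norm $1$.
By (a),
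$$
\cor_{L_2/k_2}\bigl((w)\cup[D\otimes_LL_2]\bigr)=(N_{L_2/k_2}w)\cup\beta=0 .
$$
So \eqref{eq:kernel} shows that $H^3(k_2)\to H^3(k')$ is injective.

Extend the residue field from $k$ to $k'$.
Let $K'$ be the resulting field and $\Delta'$ the division algebra underlying $A_{K'}$.
The generic point of $E$ is an element of $D\otimes_LL'$ with reduced norm $w$.
Hence $w$ defines a class in $W(\Delta')$.
Its image under $r_\gamma$ is the restriction to $k'$ of the class in \eqref{eq:order},
and so has order $m$.
By \eqref{eq:onto}, the torsion group $\SK_1(\Delta')\cong\SK_1(A_{K'})$
has an element of order $m$.
Now \eqref{eq:generic} shows that $m$ divides $\nu(A)$.

For the last sentence of the theorem, suppose that $p\mid e$
and that $p^2$ divides $\ind\Delta=e\cdot\ind D$.
Then $p$ divides $e/p$ or $\ind D$, and in the latter case it divides $f$.
So $m=p$ satisfies the hypothesis, and the theorem is proved.

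In proving the corollary we may take $m>1$ to be a power of a prime $p$.
Over a non-archimedean local field, every central division algebra
is split by an unramified extension and has ramification index equal to its index.
If $m^2$ divides this index then $m$ divides $e/m$, and the theorem applies.
Over an archimedean field the index is at most $2$, so there is nothing to prove.
Over a global field the index is the least common multiple of the local indices.
Hence $m^2$ divides the index at some place, which must be non-archimedean.
This proves (i).

For (ii) we use induction on $n$.
The case $n=0$ is either vacuous or covered by (i).
Write $F=F_1(x_n)$ and let $j=\exp(A)/p$.
Since the characteristic is $0$, every completion of $A$ at a closed point
of the affine line over $F_1$ is split by an unramified extension.
Suppose that $j[A]$ is ramified at such a point.
Then the ramification index of $A$ there divides $\exp(A)$ but not $j$.
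It is therefore divisible by $m^2$, and the theorem applies.
Otherwise $j[A]$ is a non-zero class coming from $\Br(F_1)$,
by the Auslander--Brumer--Faddeev theorem.
Choose an $F_1$-rational point at which $A$ is unramified.
The exponent of the residue algebra there divides $\exp(A)$ but not $j$,
so it is divisible by $m^2$.
The induction hypothesis together with \eqref{eq:inertial} and \eqref{eq:generic} gives (ii).

Over $F_0(x_1,x_2)$ with $F_0$ algebraically closed of characteristic $0$,
index and exponent coincide by de Jong \cite{dejong}.
Finally, $\SK_1(A_K)$ is the group of $R$-equivalence classes of $G(K)$,
by Voskresenski\u\i\ \cite[\S 18.2]{vosk}.
This group is trivial for every $K$ if $G$ is retract rational, see \cite{gille}.
This completes the proof of the corollary.

\begin{example}
Let $M$ be the maximal real subfield of the $19$-th cyclotomic field.
It is cyclic of degree $9$ over $\Q$.
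Since $2$ is a primitive root modulo $19$, the prime $2$ is inert in $M$.
Hence the cyclic algebra $A=(M/\Q,\tau,2)$, with $\tau$ a generator of $\Gal(M/\Q)$,
has local index $9$ at $2$.
The norm one group $\SL_1(A)$ is an $80$-dimensional $\Q$-group that is not retract rational,
although $\SK_1(A)$ vanishes over $\Q$ and over every number field \cite{wang}.

Hanke's noncrossed product $\Delta=D((\x,\wt\sigma))$ over $\Q((t))$
has $e=f=3$, so $3$ divides $\nu(\Delta)$.
Every non-zero element of the cubic field $Z(D)$ is a reduced norm from $D$,
by the Hasse--Schilling theorem.
Thus $W(\Delta)=0$ by Hilbert's Theorem~90,
and the extension of the residue field in the proof cannot be omitted.
\end{example}

\begin{remarks}
The first algebras with $\SK_1\neq0$ are due to Platonov \cite{platonov}.
They are defined over twice iterated Laurent series fields,
and their residue algebra is a non-cyclic abelian field extension.
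For an algebra over a number field, the residue character at a finite place is cyclic.
The proof above replaces Platonov's second variable by a noncommutative residue algebra.
The map \eqref{eq:onto} is not new:
it is part of the description of $\SK_1$ over valued fields
by Draxl \cite{draxl} and Ershov \cite{ershov}.
What is added here is that its target always becomes non-trivial,
by way of \eqref{eq:inv} and the vanishing of the corestriction in \eqref{eq:kernel}.

Merkurjev \cite{merk93,merk06} proved Suslin's conjecture over all fields
for algebras of index divisible by $4$.
His proof rests on Rost's description of $\SK_1$ of a biquaternion algebra
in terms of quadratic forms.
Rehmann, Tikhonov and Yanchevski\u\i\ \cite{rty} reduced the conjecture to cyclic algebras.
To our knowledge it was open for algebras of odd index over global and local fields.
For these fields the lower bound on $\nu(A)$ also goes beyond Merkurjev's theorem
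when the index is divisible by $16$.

The method needs a valuation at which the index of $A$ stays divisible by $p^2$.
It says nothing about an algebra whose index becomes squarefree over every completion.
For odd $p$ we have not been able to treat such algebras.
\end{remarks}

\begin{proofofkernel}
If $B=L$ then $E$ is a point, so let $\deg B>1$.
Let $k_s$ be a separable closure of $k$ containing $L$,
and let $\Gamma_L\subseteq\Gamma$ be the Galois groups of $k_s$ over $L$ and $k$.
We use the following results on a torsor $X$ under a simply connected semisimple group.
They are in \cite[Part~II, \S\S 6, 9 and App.~B]{gms} and \cite[App.~B]{eklv},
and rest on Kahn \cite{kahn}.
The group $H^1_{\rm Zar}(X_{k_s},\cK_2)$ is free abelian.
It has a basis indexed by the simple factors of the group over $k_s$ and permuted by $\Gamma$,
and each basis element is pulled back from the corresponding factor of $X_{k_s}$.
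There is an exact sequence
$$
H^1_{\rm Zar}(X_{k_s},\cK_2)^\Gamma\overset{\delta_X}{\lra}
\ker\bigl(H^3(k)\to H^3(k(X))\bigr)\lra\CH^2(X),
$$
and $\CH^2(X)=0$.
The map $\delta_X$ is a connecting homomorphism in Galois cohomology,
and it commutes with pull-back and with corestriction.

Let $E_1$ be the $L$-variety $\Nrd_B(y)=w$, which is a torsor under $\SL_1(B)$.
Let $c_1$ be the basis element of $H^1_{\rm Zar}((E_1)_{k_s},\cK_2)$.
Then $\delta_{E_1}(c_1)$ is the Rost invariant of $E_1$,
and it is a multiple of $(w)\cup[B]$ by \cite[Part~II, \S 11]{gms}.

The variety $E$ is a torsor under the Weil restriction of $\SL_1(B)$.
Let $c$ be the pull-back of $c_1$ along the projection $E_L\to E_1$.
The group $\Gamma$ permutes the simple factors transitively,
and $\Gamma_L$ is the stabilizer of the factor belonging to $c$.
So $H^1_{\rm Zar}(E_{k_s},\cK_2)^\Gamma$ is generated by $\sum_{g\in\Gamma/\Gamma_L}gc$.
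The kernel of $H^3(k)\to H^3(k(E))$ is therefore generated by
$$
\delta_E\Bigl(\sum_{g\in\Gamma/\Gamma_L}gc\Bigr)
=\cor_{L/k}\delta_{E_L}(c)=\cor_{L/k}\delta_{E_1}(c_1),
$$
which is a multiple of $\cor_{L/k}((w)\cup[B])$. \qed
\end{proofofkernel}

\end{document}
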